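\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\title{{\bf Counting the biLipschitz Pieces of\\ Lipschitz Maps between Carnot Groups}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{teo}{Theorem}[section]
\newtheorem{co}[teo]{Corollary}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{defi}[teo]{Definition}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{fac}[teo]{Fact}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\tF}{\widetilde F}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\avg}{avg}

\begin{document}
\maketitle
\begin{abstract}
Let $G$ be a Carnot group of step $s\ge2$. We split any $1$-Lipschitz map
from an arbitrary subset of the unit ball of $G$ to a Carnot group into
$\exp(\delta^{-(2-2/s)-o(1)})$ pieces with biLipschitz constant $C/\delta$
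and a set whose image has Hausdorff content less than $\delta$. We then
show that the exponent $2-2/s$ is optimal for every such $G$.
\end{abstract}

\section{Introduction}

David \cite{D} and Jones \cite{J} discovered in 1988 that a Lipschitz map
on a Euclidean cube with a large image has large biLipschitz pieces.
Jones's theorem cuts the cube into $N$ such pieces and a garbage set whose
image has Hausdorff content less than $\delta$, with $N$ independent of the
map. Schul \cite{Sc} later allowed any metric space as the target.

Meyerson \cite{Me} proved Jones's theorem for maps between Carnot groups,
assuming that the first group is discretizable and that the map is defined
on a whole cube. Li \cite{Li} removed the first assumption and obtained the
biLipschitz constant $C/\delta$; maps from a group to itself are also
covered by \cite{GD}. Metric targets cannot be allowed here \cite{LLR}.
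Maps defined only on a subset need not extend. For them, differentiation
\cite{Ma} gives a countable decomposition without bounds; see also
\cite{DK}.

Neither \cite{Me} nor \cite{Li} states a rate for $N$. The first argues by
compactness. The second counts cubes on which a certain coefficient exceeds
$\exp(-\delta^{-C})$, which leads to a doubly exponential bound.

We find the correct exponent, and it depends on the step $s\ge2$ of the
domain. Theorem \ref{main} gives, for every Carnot target, for maps on
arbitrary subsets, and with biLipschitz constant $C/\delta$,
\[
\log N\le
\begin{cases}
C\,\delta^{-(2-2/s)}\log^8(1/\delta)&\text{if }s\ge3,\\
C_\theta\,\delta^{-1-\theta}\ \text{ for every }\theta>0&\text{if }s=2.
\end{cases}
\]
Theorem \ref{lower} gives, for every group of step $s$, a Carnot target and
globally defined maps for which pieces with biLipschitz constant $L$ require
\[
\log N\ge c\,\delta^{-(2-2/s)}/\log(2L)-C .
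\]
Thus the bounds agree up to logarithms when $s\ge3$, and up to
$\delta^{-o(1)}$ when $s=2$. We do not close these remaining gaps.

The exponent arises as follows. A Lipschitz map can oscillate with relative
amplitude $\beta$ at $\beta^{-2}$ scales. An oscillation placed in layer
$s-1$ of the target moves points by a relative distance $\beta^{1/(s-1)}$.
A line in the top layer of the domain has dimension $s$, so this is enough
to support an image of content $\delta=\beta^{s/(s-1)}$.

Section 2 proves the decomposition, and Section 3 constructs the examples.

\section{Jones-Type Decomposition with the Optimal Exponent}

\subsection{Brief Outline}

Section 2.2 fixes notation. Section 2.3 discards the points of high
multiplicity and introduces an energy that satisfies a Carleson estimate.
Section 2.4 compares the map with a linear map on balls of small energy,
and Section 2.5 shows that this linear map is not too degenerate. The main
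theorem is proved in Section 2.6, and Section 2.7 records a consequence.

\subsection{Definitions}

A \textbf{Carnot group} of step $s$ is a simply connected Lie group $G$
with Lie algebra $\g=\g_1\oplus\dots\oplus\g_s$, where
$[\g_1,\g_i]=\g_{i+1}$, $\g_s\neq0$ and $\g_{s+1}=0$. We identify $G$ with
$\g$, so the product is given by the Baker--Campbell--Hausdorff (BCH)
formula, and $v_i$ denotes the component of $v$ in $\g_i$. Fix an inner
product making the layers orthogonal. Let $d$ be the
Carnot--Carath\'eodory distance and $\Delta_\lambda$ the dilations. Put
$n=\dim\g$ and $Q=\sum i\dim\g_i$, and write $h^Q$ for Hausdorff content.
Lebesgue measure $|\cdot|$ is left and right invariant, and is a multiple of
Hausdorff $Q$-measure. We have $d(0,v)\approx\max_i|v_i|^{1/i}$, and we set
\[
|v|_\rho=\max_i\rho^{-i}|v_i| .
\]

Throughout Section 2, $G$ has step $s\ge2$, $H$ is a Carnot group with Lie
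algebra $\h$, $A\subset B(0,1)\subset G$, and $F:A\to H$ is $1$-Lipschitz.
Fix $\kappa\in(1,2)$ with $\kappa\ge2-2/s$. Implicit constants depend only
on $G,H,\kappa$. Let $\delta$ be a sufficiently small power of $1/4$, and put
\[
\cL=\log(1/\delta),\qquad \eps_0^2=\delta^\kappa\cL^{-4},\qquad
\rho_i=\delta^{p^i}\quad(1\le i\le7).
\]
Here $p$ is a large integer depending only on $G$ and $\kappa$. Write
$\rho_3=4^{-J'}$ and $\rho_7=4^{-J}$, so $J\lesssim\cL$. A quantity is
\textbf{negligible} if it is $O(\delta^{Q+4})$. In particular
$\rho_{i+1}^{1/s}/\rho_i^s$ is negligible.

\begin{fac}\label{inv}
Let $x,y$ lie in a fixed bounded set and let $r,\rho\lesssim1$. Left or
right translation by an element of $B(0,\rho)$ changes the uniform
probability measure on $xB(0,r)y$ by $O(\rho^{1/s}/r)$ in total variation.
\end{fac}

Indeed, conjugation by $x^{\pm1}$ or $y^{\pm1}$ maps $B(0,\rho)$ into
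$B(0,C\rho^{1/s})$, and $|B(0,r)|$ is proportional to $r^Q$.

\subsection{Three key properties}

\subsubsection{Bounded multiplicity}

We first make $F$ regular in the sense of David and Semmes \cite{DS}.

\begin{lem}\label{mult}
There is $Z_0\subset A$ with $h^Q(F(Z_0))\lesssim\delta$ such that, once
$A$ is replaced by the closure of $A\setminus Z_0$, the
$\lambda$-neighborhood of $F^{-1}(B(z,\lambda))$ has measure
$\lesssim\lambda^Q/\delta$ for all $z\in H$ and $\lambda>0$.
\end{lem}

\begin{proof}
Put $x\in Z_0$ if, for some $\lambda_x$, the $\lambda_x$-neighborhood $V_x$
of $F^{-1}(B(F(x),\lambda_x))$ has measure greater than
$\lambda_x^Q/\delta$. This forces $\lambda_x<1$. Choose disjoint balls
$B(F(x),2\lambda_x)$ whose fivefold enlargements cover $F(Z_0)$. Since $F$
is $1$-Lipschitz, the corresponding sets $V_x\subset B(0,2)$ are disjoint,
so $\sum\lambda_x^Q\lesssim\delta$. If $B(z,\lambda)$ contains $F(x)$ for
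some $x\notin Z_0$, then it lies in $B(F(x),2\lambda)$. This gives the
second assertion.
\end{proof}

We make this replacement from now on, extending $F$ by continuity.

\subsubsection{Lifting of paths}

For a rectifiable path $\alpha$ in $\h_1$, let $E(\alpha)\in H$ be the
increment of its horizontal lift. It is a finite sum of iterated integrals
of $\alpha'$. Changing one factor at a time, we find for paths of length
$\lesssim\rho$ that
\begin{equation}\label{lift}
\begin{aligned}
|E(\alpha)-E(\bar\alpha)|_\rho&\lesssim\|\alpha-\bar\alpha\|_\infty/\rho,\\
|E(\alpha)-E(\bar\alpha)-dE_{\bar\alpha}(\alpha-\bar\alpha)|_\rho
&\lesssim\|\alpha'-\bar\alpha'\|_1^2/\rho^2 .
\end{aligned}
\end{equation}

Let $\mathfrak f$ be the free nilpotent Lie algebra on $\g_1$ whose step is
the larger of the steps of $G$ and $H$. Fix a graded linear right inverse
$\iota$ of the projection $\pi:\mathfrak f\to\g$. A linear map
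$M:\g_1\to\h_1$ extends to a homomorphism $\widehat M:\mathfrak f\to\h$.
Put $\varphi_M=\widehat M\iota$. This is a graded linear map that depends
polynomially on $M$. For a horizontal path $\gamma$ in $G$, write $M\gamma$
for the image of its first layer. Then $E(M\gamma)$ is $\widehat M$ applied
to the increment of the lift of $\gamma$ to $\mathfrak f$. This has two
consequences.

\medskip\noindent
(a) Each $v\in G$ is the endpoint of a horizontal path $\gamma$ from $0$, of
length $\lesssim d(0,v)$, with $E(M\gamma)=\varphi_Mv$ for every $M$.

\medskip\noindent
(b) Suppose $|E(M\gamma)|_r\le\eta$ for some $r$ and all horizontal loops of
length at most $r$. Then $\|\widehat M|_{\ker\pi}\|\lesssim\eta$. Hence
\[
|\varphi_M[v,w]-[\varphi_Mv,\varphi_Mw]|\lesssim\eta|v||w|,\qquad
|E(M\gamma)-\varphi_M(x^{-1}y)|_\rho\lesssim\eta
\]
for all $v,w$ and all horizontal paths $\gamma$ from $x$ to $y$ of length
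$\lesssim\rho$.

\subsubsection{A Carleson estimate}

Extend the first layer of $F$ to a $C$-Lipschitz map $g:G\to\h_1$, and let
$Dg(x):\g_1\to\h_1$ be its horizontal derivative. All maps $M$ below satisfy
$|M|\le\|Dg\|_\infty$.

\begin{defi}\label{sing}
Given $M$, let $\mu\le\sigma$ be the two smallest of the $n$ singular values
of $\varphi=\varphi_M$, with orthonormal singular vectors $e\in\g_j$ and
$e'\in\g_{j'}$. Let $P$ be the orthogonal projection of $\h$ onto
$\varphi(e^\perp)^\perp$, so that $P\varphi e=\varphi e$. Let $t$ be the
least power of $2$ with $t\ge\max(\mu,\delta^2)$, and put
\[
\chi(v)=(|Pv-\varphi e|-\vartheta t)_+ .
\]
\end{defi}

The small constant $\vartheta$ is fixed in Proposition \ref{sep}. The
function $\chi$ is convex and $1$-Lipschitz. Let $\|\cdot\|_*$ denote the
sum of the singular values, and define
\[
\Psi(M)=\sum_{t'}\big(\|(\varphi_M,t'\,\mathrm{id})\|_*+C|M|^2\big).
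\]
Here $(\varphi_M,t'\,\mathrm{id})$ maps $\g$ to $\h\oplus\g$, and $t'$ runs
over the $O(\cL)$ possible values of $t$.

\begin{lem}\label{conv}
If $C$ is large, then for each $M$ there is a linear form $L_M$ with
\[
\Psi(M')\ge\Psi(M)+L_M(M'-M)+|M'-M|^2+c\,\chi(\varphi_{M'}e)
\quad\text{for all }M'.
\]
\end{lem}

\begin{proof}
Let $e_1,\dots,e_n=e$ be orthonormal singular vectors of $\varphi$, and let
$f_i$ be the unit vector along $(\varphi e_i,te_i)$. For any $\varphi'$, the
vectors $f_1,\dots,f_{n-1}$ and $(P\varphi'e,te)$ are orthogonal. Therefore
\[
\|(\varphi',t\,\mathrm{id})\|_*\ge
\sum_{i<n}\langle f_i,(\varphi'e_i,te_i)\rangle+\sqrt{|P\varphi'e|^2+t^2},
\]
with equality at $\varphi'=\varphi$. If $|v_0|\le t$, the function
$\sqrt{|v|^2+t^2}$ exceeds its tangent at $v_0$ by at least $ct$ on the
sphere $|v-v_0|=\vartheta t$. By convexity it exceeds it by
$c(|v-v_0|-\vartheta t)_+$ everywhere. For $t'\ne t$, use only the convexity
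of $\|\cdot\|_*$. Finally, $\varphi_{M'}$ is affine in $M'$ up to
$O(|M'-M|^2)$, and the quadratic terms of $\Psi$ absorb this error.
\end{proof}

Let $w_k$, $k\in\mathbb Z$, be independent and uniform in $B(0,4^{-k})$.
Let $\nu_k$ be the law of $w_kw_{k+1}\cdots$, and put
$M_k(x)=\int Dg(xv)\,d\nu_k(v)$. Then
$M_k(x)=\mathbb E\,M_{k+1}(xw_k)$.

\begin{defi}
For $r=4^{-k}$ and $\dist(x,A)\le r$, the \textbf{energy} is
\begin{align*}
\cE_k(x)={}&\big[\mathbb E\,\Psi(M_{k+J}(xw_k\cdots w_{k+J-1}))
-\Psi(M_k(x))\big]\\
&+r^{-Q}|\{y\in B(x,2r):\dist(y,A)>\rho_5r\}| .
\end{align*}
For other $x$ we set $\cE_k(x)=0$.
\end{defi}

\begin{lem}\label{carl}
If $B$ is a ball of radius $4^{-l}$, then
$\sum_{k\ge l}\int_B\cE_k\lesssim\cL^2|B|$.
\end{lem}

\begin{proof}
The bracket is nonnegative at every $x\in G$. On $B$ it is unchanged if
$Dg$ is replaced by $1_{3B}Dg$. After this replacement its integral over $G$
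is $I_{k+J}-I_k$, where $I_k=\int(\Psi(M_k)-\Psi(0))=O(\cL|B|)$. The sum
telescopes to $O(J\cL|B|)$. A point $y\in3B$ contributes to the second term
only if $\rho_5r<\dist(y,A)\le3r$, hence for $O(\cL)$ values of $k$.
\end{proof}

\subsection{Balls of small energy}

Fix $k$ and $x_0$ with $\dist(x_0,A)\le4^{-k}$. Translate and dilate so that
$k=0$ and $x_0=0$; this preserves the conclusion of Lemma \ref{mult}. Put
\[
\eps^2=\cE_0(0)+\delta^{Q+4},\qquad M=M_0(0),\qquad
O=\{\dist(\cdot,A)>\rho_5\},
\]
and use Definition \ref{sing} for this $M$. In Sections 2.4 and 2.5 we
assume $\eps\le\eps_0$. Let $B^i=B(0,r_i)$ for $1\le i\le4$, where $r_1=1/2$
and each radius is a small constant multiple of the previous one. Extend $F$
to $G$ by a Borel choice of nearest point in $A$. Then
$d(F(x),F(y))\le d(x,y)+2\rho_5$ for $x,y\notin O$. Put
\[
\xi(x,w)=F(x)^{-1}F(xw)\ \text{ if }x,xw\notin O,\qquad
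\xi(x,w)=0\ \text{ otherwise.}
\]

Let $g_0(x)=\avg_{w\in B(0,\rho_6)}g(wx)$ and $\Theta=|Dg_0-M|+1_O$. The
derivative $Dg_0(x)=\avg_wDg(wx)$ is continuous. On $B(0,2)$ we have
$|g_0-g|\le\rho_5$, and by Fact \ref{inv} the derivative differs negligibly
from $\avg_wM_J(wx)$. Lemma \ref{conv}, Jensen's inequality and Fact
\ref{inv} give
\begin{equation}\label{small}
\int\Theta^2\,d\nu_0+\int_{B^1}\Theta^2
+\int_{B^1}\chi(\varphi_{M_{J'}(x)}e)\,dx\lesssim\eps^2 .
\end{equation}
Here we used that the law of each product $w_0\cdots w_m$ has bounded
density, which is bounded below on $B^1$.

Let $\gamma$ be a horizontal path in $B(0,2)$ from $x\notin O$ to
$y\notin O$, of length $\lesssim\rho$, where $\rho\ge\rho_4$. Then
\begin{equation}\label{path}
|F(x)^{-1}F(y)-E(g_0\circ\gamma)|_\rho
\lesssim\rho^{-1}\int_\gamma1_O+\eps^2 .
\end{equation}
To see this, note that $\gamma$ stays within $a=\rho_5+\int_\gamma1_O$ of
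$A$. Cut it into $O(\rho/a)$ arcs of length at most $a$, and join the images
of their endpoints by geodesics. The resulting path has length
$\lesssim\rho$, and its first layer is within $O(a)$ of $g_0\circ\gamma$.
Now apply \eqref{lift}.

Next let $\gamma$ be a horizontal path from $0$ of length $\lesssim\rho_4$,
let $x\in B^1$, and let $k\in\{0,J'\}$. By Fact \ref{inv}, the $\nu_k$-mean
over $v$ of $Dg_0(xvy)$ differs negligibly from $M_k(x)$, for every point
$y$ of $\gamma$. Expand $E$ about the mean of the paths $g_0(xv\gamma)$. The
linear term in \eqref{lift} averages to zero, so
\begin{equation}\label{mean}
\Big|\int E(g_0(xv\gamma))\,d\nu_k(v)-E(M_k(x)\gamma)\Big|_{\rho_4}
\lesssim\int\avg_{y\in\gamma}\Theta^2(xvy)\,d\nu_k(v)+\eps^2 .
\end{equation}

\begin{lem}\label{taylor}
We have $|\varphi[v,w]-[\varphi v,\varphi w]|\lesssim\eps^2|v||w|$. There is
a function $\beta\ge0$ on $B^2$, with $\|\beta\|_2\lesssim\eps$ and
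$\beta\ge1$ on $O$, such that
\begin{equation}\label{T}
|F(x)^{-1}F(y)-\varphi(x^{-1}y)|_\rho\lesssim\beta(x)+\beta(y)
\end{equation}
whenever $x,y\in B^2\setminus O$ and $\rho\ge\max(d(x,y),\rho_4)$.
\end{lem}

\begin{proof}
Let $\gamma$ be a loop at $0$ of length at most $\rho_4$. Apply \eqref{path}
to $v\gamma$ when $v\notin O$, and the trivial bound when $v\in O$. Then
\eqref{mean} with $k=0$, $x=0$, and \eqref{small}, give
$|E(M\gamma)|_{\rho_4}\lesssim\eps^2$. So (b) of Section 2.3.2 holds with
$\eta\approx\eps^2$.

Let $\beta$ be $\eps$ plus the Hardy--Littlewood maximal function of
$1_{B^1}\Theta$. By \eqref{lift}, \eqref{path} and (b), it suffices to join
$x$ to $y$ by a path of length $\lesssim r=d(x,y)$ with
$\int_\gamma\Theta\lesssim r(\beta(x)+\beta(y))$. We use a pencil of curves,
as in \cite{Se}. For $i\ge0$ choose independent uniform points
$x_i\in B(x,2^{-i}r)$ and $y_i\in B(y,2^{-i}r)$. Join consecutive points
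$z,z'$ of the sequence $\dots,x_1,x_0,y_0,y_1,\dots$ by the left translate
of a chosen geodesic from $0$ to $z^{-1}z'$. Fixing $z^{-1}z'$ and using
right invariance, we see that the expected integral of $\Theta$ over a link
of index $i$ is $\lesssim2^{-i}r(\beta(x)+\beta(y))$. Sum over $i$.
\end{proof}

The next lemma is an averaged form of the estimate in Lyons's extension
theorem for rough paths \cite{Ly}.

\begin{lem}\label{lyons}
Let $w\in\g_i\cap B^3$, $\lambda\ge\rho_1$ and $|\varphi w|\le\lambda^i$.
For all $x\in B^3$ outside a set of measure
$\lesssim\eps^2(1+|w|/\lambda^i)^2$, we have $x,xw\notin O$ and
$d(F(x),F(xw))\lesssim\lambda$.
\end{lem}

\begin{proof}
The case $|w|\le\lambda^i$ is immediate. Otherwise put $v=w/|w|$ and
$u=\lambda^i/|w|$. For $\tau=2^{-m}|w|\ge\rho_4^i$ consider the bounded
functions
\[
a_l(x,\tau)=\big(\tau^{-l/i}|\xi(x,\tau v)_l|-C_lu^{l/i}\big)_+^{i/l},
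\]
and take their $L^2$ norms over $B(0,r_2-C\tau^{1/i})$. For $l\le i$ let
$C_l=1$. Then \eqref{T} gives $\|a_l(\cdot,\tau)\|_2\lesssim\eps$.

Let $l>i$ and $x'=x\cdot\tau v$. Layer $l$ of a product is the sum of the
two components in that layer, plus a homogeneous polynomial in the lower
layers. Since $2^{1-l/i}<1$, a large $C_l$ absorbs the terms involving only
$u$, and we get
\begin{align*}
a_l(x,2\tau)\le{}&\tfrac12\big(a_l(x,\tau)^{l/i}+a_l(x',\tau)^{l/i}\big)^{i/l}\\
&+C\sum_{l'<l}\big(a_{l'}(x,\tau)+a_{l'}(x',\tau)\big)+C1_O(x').
\end{align*}
The first term has norm at most
$2^{-1+\max(i/l,1/2)}\|a_l(\cdot,\tau)\|_2$, and this factor is less than
$1$. Iterating in $\tau$ and inducting on $l$ gives
$\|a_l(\cdot,\tau)\|_2\lesssim\eps+(\rho_4^i/\tau)^c$, where $c>0$ depends
only on $s$. For $\tau=|w|$ this is $\lesssim\eps$. By Chebyshev's
inequality, all the $a_l(x,|w|)$ are at most $u$ outside a set of measure
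$\lesssim\eps^2/u^2$.
\end{proof}

In the direction $e$, the component seen by $P$ obeys a bound of order
$\eps^2$ rather than $\eps$. Put $V(x,\tau)=\xi(x,\tau e)_j/\tau$.

\begin{lem}\label{line}
If $\tau\ge\rho_1^j$ and $\tau e\in B^3$, then
$\int_{B^3}\chi(V(x,\tau))\,dx\lesssim\eps^2\cL$.
\end{lem}

\begin{proof}
For $\tau'\ge\rho_4^j$ the function $V(\cdot,\tau')$ is bounded. Let
$x'=x\cdot\tau'e$ and $x''=x'\cdot\tau'e$. Each BCH bracket in layer $j$
contains at least two components from lower layers. So \eqref{T}, and
$\beta\ge1$ on $O$, give
\[
\big|V(x,2\tau')-\tfrac12(V(x,\tau')+V(x',\tau'))\big|
\lesssim(\beta(x)+\beta(x')+\beta(x''))^2 .
\]
Iterate this $O(\cL)$ times, down to $\tau_0\approx\rho_4^j$. Also, for
$w\in B(0,\rho_2)$, the difference $V(x,\tau)-V(xw,\tau)$ is negligible
unless one of the four endpoints lies in $O$. Thus, up to
$O(\eps^2\cL)$ in $L^1(B^3)$,
\[
V(x,\tau)=\int V(xv,\tau_0)\,d\nu(v),
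\]
where $\nu$ is the law of $w\cdot m\tau_0e$, with $w$ uniform in
$B(0,\rho_2)$ and $m$ a uniform integer in $[0,\tau/\tau_0)$. By Fact
\ref{inv} we may replace $\nu$ by $\nu*\nu_{J'}$. Apply \eqref{path} and
\eqref{mean} to the path that (a) of Section 2.3.2 assigns to $\tau_0e$.
Up to an error of the same size, this gives
$V(x,\tau)=\int\varphi_{M_{J'}(xv)}e\,d\nu(v)$. Jensen's inequality and
\eqref{small} finish the proof.
\end{proof}

The subspace $(\g_j\cap e^\perp)\oplus\g_{j+1}\oplus\dots\oplus\g_s$ is an
ideal. Let $\Pi$ be the quotient homomorphism onto
$\bar\g=\g_1\oplus\dots\oplus\g_{j-1}\oplus\mathbb Re$. Note that $e$ is
central in $\bar\g$.

\begin{lem}\label{trans}
Let $x,y\in B^2$ satisfy $\beta(x),\beta(y)\le b$, with $b/\sigma$
sufficiently small. Suppose $\rho\ge\rho_4$,
$|\Pi(x^{-1}y)|_\rho\lesssim1$ and $d(F(x),F(y))\lesssim\sigma^{1/j}\rho$.
Then $|F(x)^{-1}F(y)-\varphi(x^{-1}y)|_\rho\lesssim b$.
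\end{lem}

\begin{proof}
By \eqref{T} it suffices to show that $r=d(x,y)\lesssim\rho$. If $r/\rho$ is
large, then for some $i\ge j$ the part of $(x^{-1}y)_i$ orthogonal to $e$
has size $\gtrsim r^i$. So \eqref{T} at scale $r$ gives
$\sigma r^i\lesssim|(F(x)^{-1}F(y))_i|\lesssim\sigma^{i/j}\rho^i
\lesssim\sigma\rho^i$.
\end{proof}

\subsection{Nondegeneracy}

\begin{prop}\label{nondeg}
If $\eps\le\eps_0$, then $\mu\sigma\gtrsim\delta$.
\end{prop}

The proof occupies this subsection. We first use straight lines. Let
$\lambda=\delta^3$, and consider the points $x\cdot\tau e\cdot\tau'e'$ with
\[
\tau\in C\lambda^j\mathbb Z\cap\Big[0,\frac{\lambda^j}{\mu+C\eps_0}\Big],
\qquad
\tau'\in C\lambda^{j'}\mathbb Z\cap
\Big[0,\frac{\lambda^{j'}}{\sigma+C\eps_0}\Big].
\]
They are $\lambda$-separated, because brackets of $e$ and $e'$ lie above
layers $j$ and $j'$. By Lemma \ref{lyons} and averaging over $x\in B^4$,
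there is an $x$ for which half of them lie outside $O$ and are mapped within
$O(\lambda)$ of $F(x)$. Lemma \ref{mult} gives
$(\mu+\eps_0)(\sigma+\eps_0)\gtrsim\delta$, which proves the proposition if
$\mu\ge\eps_0$.

From now on let $\mu<\eps_0$. Since $\eps_0^2/\delta$ is small, we get
$\sigma\gtrsim\delta/\eps_0$. We shall find longer, curved sets on which $F$
is nearly constant. Fix $q\in(1,\kappa)$ with $q\le1+\frac1{2s}$, and put
\[
u_0=20t+\frac{\delta}{\sigma\cL},\qquad
\eta(u)=\eps_0^2\cL\Big(\frac1{u^\kappa}+\frac1{u\sigma}\Big).
\]
Both $u_0/\sigma$ and $\eps_0^2\cL/\sigma^2$ tend to $0$ with $\delta$.
For $u_0\le u\le\sigma$, the bound $u_0\gtrsim\delta/\cL$ gives
\begin{equation}\label{eta}
\eta(u)\lesssim\cL^{\kappa-3}(u_0/u)^\kappa
+\delta^{\kappa-1}\cL^{-2}\,u_0/u\lesssim\cL^{-1}(u_0/u)^q .
\end{equation}

Put $\tF=(\Pi,F)$ and $\Phi=(\Pi,\varphi)$, with values in
$\bar\g\oplus\h$. Then $|\Phi w|\gtrsim\sigma|w|$. As $\eps\le\sigma$, Lemma
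\ref{taylor} gives $|\Phi[v,w]|\lesssim|\Phi v||\Phi w|$.

We shall choose a large integer $K$, then a large $R$, and finally take
$\delta$ small. For the rest of this subsection implicit constants may
depend on $K$ and $R$, and $o(1)$ tends to $0$ as $R\to\infty$ with $K$
fixed. Define norms on $\bar\g\oplus\h$ and on $\g$ by
\[
\|\zeta\|_\lambda=\max_i(R^i\lambda)^{-i}|\zeta_i|,\qquad
\|w\|_\lambda=\|\Phi w\|_\lambda .
\]
Since $(i+l)^2>i^2+l^2$, the Lie bracket has norm $o(1)$ in both spaces.
So, for vectors whose norms are bounded in terms of $K$, \emph{the group
product equals the sum up to $o(1)$}. We use this without further comment.

\begin{lem}\label{flat}
There is a compact set $Y\subset B^4\setminus O$, on which $F$ is
continuous, such that $|B^4\setminus Y|\lesssim\eps^2\cL/\sigma^2$ and the
following hold for $x,y\in Y$.

(i) If $\rho\ge\rho_4$ and $|\tF(x)^{-1}\tF(y)|_\rho\le1$, then
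$d(x,y)\lesssim\rho/\sigma$.

(ii) Let $\rho_1\le\lambda\le\delta^5$, and let $\Gamma\ge1$ be independent
of $R$. If $\|x^{-1}y\|_\lambda\le\Gamma$ or
$\|\tF(x)^{-1}\tF(y)\|_\lambda\le\Gamma$, then
\begin{equation}\label{F}
\|\tF(x)^{-1}\tF(y)-\Phi(x^{-1}y)\|_\lambda=o(1).
\end{equation}
\end{lem}

\begin{proof}
We require $\beta\le c_R\sigma$ on $Y$, with $c_R$ small in terms of $R$.
If $r=d(x,y)\ge\rho_4$, then \eqref{T} gives
$|\tF(x)^{-1}\tF(y)|_r\gtrsim\sigma$. This proves (i).

Let $\lambda\in[\rho_1,\delta^2]$ and $w\in\g_i$ with $\|w\|_\lambda\le6$,
so that $|w|\lesssim\lambda^i/\sigma$. We claim that \eqref{F} holds for
$y=xw$ and all $x\in B^3$ outside a set of measure
$\lesssim\eps^2/\sigma^2$. The $\Pi$-component has no error. In layers
$l\le i$, \eqref{T} bounds the error by
$O((\beta(x)+\beta(y))\lambda^l/\sigma)$, which suffices when both values of
$\beta$ are at most $c_R\sigma$. In layers $l>i$, Lemma \ref{lyons} bounds
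it by $(CR^i\lambda)^l$ with $C$ independent of $R$, and this is
$o(1)(R^l\lambda)^l$. Any $w\in\g$ with $\|w\|_\lambda\le5$ is a product of
$s$ such homogeneous vectors, so the claim holds for it too.

We now also require of $x\in Y$ that, for each dyadic
$\lambda\in[\rho_1,\delta^2]$, estimate \eqref{F} holds for $y=xw$ and all
but a proportion $10^{-n}$ of the $w$ with $\|w\|_\lambda\le5$. Markov's
inequality gives the measure bound, and Lusin's theorem gives compactness and
continuity. If $x,y\in Y$ and $\|x^{-1}y\|_\lambda\le1$, some point $xw$
with $\|w\|_\lambda\le3$ is good for both $x$ and $y$. Hence \eqref{F} holds
for $x,y$. Rounding up extends this to all
$\lambda\in[\rho_1,\delta^2]$.

For (ii) it therefore suffices to show $\|x^{-1}y\|_{2\Gamma\lambda}\le1$.
This is clear under the first hypothesis. Under the second, define
$\lambda'$ by $\|x^{-1}y\|_{\lambda'}=1$. By (i), $\lambda'\le\delta^2$. If
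$\lambda'\ge2\Gamma\lambda$, then
$\|\tF(x)^{-1}\tF(y)\|_{\lambda'}\le1/2$, contradicting \eqref{F} at scale
$\lambda'$.
\end{proof}

For $x,y\in Y$ define
\[
\zeta(x,y,\tau)=\tF(x)^{-1}\tF(y)-(\tau e,0),\qquad
\ell(x,\tau)=\inf\{\lambda:\min_{y\in Y}\|\zeta(x,y,\tau)\|_\lambda\le1\}.
\]
Thus $\ell(x,\tau)$ is small if some point at height about $\tau$ above $x$
has nearly the same image as $x$. Since $(e,0)$ is central,
\begin{equation}\label{coc}
\zeta(x,y,\tau)\,\zeta(y,z,\tau')=\zeta(x,z,\tau+\tau').
\end{equation}
Let $U_\lambda=\{w\in\g:\|w\|_\lambda\le2\}$.

\begin{lem}\label{dens}
Let $\rho_1\le\lambda\le\delta^5$, let $X\subset Y$, and let $y:X\to Y$ be
measurable with $\|\zeta(x,y(x),\tau)\|_\lambda\le1$. Give $x\in X$ Lebesgue
measure and $w\in U_\lambda$ the uniform probability. Then $y(x)w$ has
density at most $4^n$.
\end{lem}

\begin{proof}
If $y(x)U_\lambda$ meets $y(x')U_\lambda$, then
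$\|y(x)^{-1}y(x')\|_\lambda\le4+o(1)$. By \eqref{coc} and two uses of Lemma
\ref{flat}(ii), $\|x^{-1}x'\|_\lambda\le8$. So the $x$ for which
$y(x)U_\lambda$ contains a given point have measure at most
$4^n|U_\lambda|$.
\end{proof}

Put $\tau_*=\delta^{6j}$ and $B_\tau=B(0,r_4-\delta^{-2}\tau^{1/j})$. Call
$(\tau,\lambda)$ \textbf{admissible} if its ratio $u=\lambda^j/\tau$ lies in
$[u_0,\sigma]$ and $\frac12\tau_*(u_0/u)^{\log_2K}\le\tau\le\tau_*$. We take
$p$ so large that this implies $\lambda,\tau^{1/j}\ge\rho_1$. This is
legitimate because $K$ will depend only on $G$ and $q$.

\begin{lem}\label{fiber}
For every admissible pair,
$|\{x\in Y\cap B_\tau:\ell(x,\tau)>\lambda\}|\le(u_0/u)^q$.
\end{lem}

\begin{proof}
If $u\ge K^{-j-1}\sigma$, try $y=x\cdot\tau e$. By Lemma \ref{lyons}, and
because $R$ is large, this works outside a set of measure
$\lesssim\eta(u)$. So \eqref{eta} applies.

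For smaller $u$ we use downward induction. Every pair with first entry in
$[\tau/K,\tau]$ and ratio in $[2u,\sigma]$ is admissible, and we assume the
lemma for these pairs.

\medskip\noindent\textbf{Step 1: a chain.}
Apply the hypothesis to $(m\tau/K,K\lambda)$ for $1\le m\le K$. After
discarding a set of $x$ of measure at most $K^{1-q}(u_0/u)^q$, we can choose
$z_m(x)\in Y$ measurably with
$\|\zeta(x,z_m,m\tau/K)\|_{K\lambda}\le1$. Put $y_0=x$ and $y_m=z_mw$, with
$w$ uniform in $U_{K\lambda}$. Each $y_m$ has density at most $4^n$. By
Lemma \ref{flat}(i), $d(x,y_m)\lesssim\tau^{1/j}/\sigma$, so
$y_m\in B_{\tau/K}$. Outside a set of pairs $(x,w)$ of measure
$\lesssim\eta(u)$, all the $y_m$ lie in $Y$.

Write $\zeta^\perp$ for the component of $\zeta$ orthogonal to $\Phi(\g)$.
Suppose that $\zeta=\zeta(x,z_K,\tau)$ has $\|\zeta^\perp\|_\lambda\le1/2$,
and define $w^*$ by $\Phi w^*=\zeta^\perp-\zeta$. If
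$\|w-w^*\|_\lambda\le1/4$ and $z_Kw\in Y$, then \eqref{F} shows that
$\ell(x,\tau)\le\lambda$. The first condition holds on a proportion
$\gtrsim1$ of $U_{K\lambda}$. So the $x$ of this kind with
$\ell(x,\tau)>\lambda$ have measure $\lesssim\eta(u)$.

By \eqref{F}, replacing $z_K$ by $y_K\in Y$ changes $\zeta^\perp$ by $o(1)$.
So we now put $\zeta=\zeta(x,y_K,\tau)$, and it remains to bound the measure
of the pairs $(x,w)$ with $\|\zeta^\perp\|_\lambda>1/3$.

\medskip\noindent\textbf{Step 2: layers above $j$.}
For $0\le m<K$ let $\ell_m=\ell(y_m,\tau/K)$, attained at $y_m'\in Y$.
Suppose that
\begin{equation}\label{sum}
\sum_m\min(1,\ell_m/\lambda)^{j+1}\le1/4 .
\end{equation}
By \eqref{coc}, $\|\tF(y'_m)^{-1}\tF(y_{m+1})\|_\lambda$ is then bounded in
terms of $K$. By \eqref{F}, this element lies within $o(1)$ of $\Phi(\g)$.
Hence
\[
\zeta^\perp=\sum_m\zeta(y_m,y_m',\tau/K)^\perp+o(1).
\]
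In a layer $i>j$, the $m$th term has $\|\cdot\|_\lambda$-norm at most
$(\ell_m/\lambda)^{j+1}$. So these layers of $\zeta^\perp$ have norm at most
$1/4+o(1)$.

The terms of \eqref{sum} with
$\ell_m\le\lambda_0=(8K)^{-1/(j+1)}\lambda$ contribute at most $1/8$. For
the others, apply the hypothesis to $(\tau/K,2^{-a}\lambda)$, where $a\ge0$
and $2^{-a}\lambda\ge\lambda_0/2$. For large $K$ the ratio $2^{-aj}Ku$ lies
in $[2u,\sigma]$. By Markov's inequality, \eqref{sum} fails on a set of
measure at most
\[
8K4^n\sum_{a\ge0}2^{(1-a)(j+1)}\Big(\frac{2^{aj}u_0}{Ku}\Big)^q
\le C_0K^{1-q}(u_0/u)^q .
\]
Here $C_0$ depends only on $G$, because $jq\le j+1/2$.

\medskip\noindent\textbf{Step 3: layers up to $j$.}
Let $b=c\min(u^{\kappa/2},\sqrt{u\sigma})$, with $c$ small in terms of $K$
and $R$, and let $y=x\cdot\tau e$. By Lemmas \ref{taylor}, \ref{lyons} and
\ref{line}, outside a set of pairs of measure $\lesssim c^{-2}\eta(u)$ we
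have $\beta\le b$ at $x,y,y_K$, and
\[
d(F(x),F(y))^j\lesssim(b+u)\tau,\qquad\chi(V(x,\tau))\le u/20 .
\]
Write $\zeta=\zeta'\omega$, where $\zeta'=(0,\xi(x,\tau e))$ and
$\omega=\tF(y)^{-1}\tF(y_K)$. For $i<j$ we have
$i/j\le1-1/s\le\kappa/2$, so
\[
|\zeta'_i|\lesssim b\tau^{i/j}\lesssim c\lambda^i .
\]
This is the one place where $\kappa\ge2-2/s$ is used. It follows that
$\zeta_i=\zeta_i'+\omega_i+O(c\lambda^i)$ for $i\le j$. Also
\[
|(\zeta')^\perp_j|\le\tau|PV(x,\tau)|\le(2t+u/20)\tau\le\lambda^j/4 .
\]

Let $\rho^j=(b+u)\tau/\sigma$, so that
$\lambda\lesssim\rho\lesssim\tau^{1/j}$. The $\Pi$-components of $\omega$
and $\zeta$ agree, and $d(F(y),F(y_K))\lesssim\sigma^{1/j}\rho$. So Lemma
\ref{trans} gives $|\omega^\perp_i|\lesssim b\rho^i$. For $i<j$ this is
$\lesssim c\lambda^i$ as above. For $i=j$ it is
$(b^2+bu)\tau/\sigma\lesssim c\lambda^j$. Thus the layers $i\le j$ of
$\zeta^\perp$ have norm at most $1/3$ when $c$ is small.

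\medskip
The total exceptional measure is at most
$(C_0+1)K^{1-q}(u_0/u)^q+O(\eta(u))$. Choose $K$ with
$(C_0+1)K^{1-q}\le1/2$, and apply \eqref{eta}.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{nondeg}]
Let $\lambda^j=C_1u_0\tau_*$, with $C_1$ large. For each
$\tau\in[\tau_*/2,\tau_*]$, Lemma \ref{fiber} gives, for at least half of
the $x\in B^4$, a point $y_\tau(x)\in Y$ with
$\|\zeta(x,y_\tau,\tau)\|_\lambda\le1$. Take $\gtrsim1/u_0$ values of
$\tau$, spaced by a large multiple of $\lambda^j$. For fixed $x$ the sets
$y_\tau U_\lambda$ are disjoint, as one sees by applying $\Pi$. By
\eqref{F}, their points in $Y$ are mapped within $O(\lambda)$ of $F(x)$.

If $j'\ge j$, then $|\Phi e'|=\sigma$, so
$|U_\lambda|\gtrsim\lambda^Q/\sigma$. If $j'<j$, we have
$|U_\lambda|\gtrsim\lambda^Q$, and we use instead the sets
$y_\tau U_\lambda\cdot\tau'e'$. Here $\tau'$ takes $\gtrsim1/\sigma$ values
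in $[0,\lambda^{j'}/\sigma]$, spaced by a large multiple of $\lambda^{j'}$.
These sets are again disjoint, because layer $j'$ of
$x^{-1}y_\tau U_\lambda$ has size $O(\lambda^{j'})$. Lemma \ref{lyons}
applies to the step $\tau'e'$ outside a set of measure
$\lesssim\eps^2/\sigma^2$.

In either case, average over $x$ and use Lemma \ref{dens}. For some $x$, the
points outside $O$ that are mapped within $O(\lambda)$ of $F(x)$ have
measure $\gtrsim\lambda^Q/(u_0\sigma)$. Lemma \ref{mult} gives
$20t\sigma+\delta/\cL=u_0\sigma\gtrsim\delta$. Hence
$t\sigma\gtrsim\delta$. In particular $t>\delta^2$, so $t\le2\mu$.
\end{proof}

\subsection{Proof of main theorem}

\begin{teo}\label{main}
Let $G$ be a Carnot group of step $s\ge2$ and homogeneous dimension $Q$, and
let $H$ be a Carnot group. Let $\kappa=2-2/s$ if $s\ge3$, and let
$\kappa\in(1,2)$ be arbitrary if $s=2$. There is $C=C(G,H,\kappa)$ with the
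following property. For every $A\subset B(0,1)\subset G$, every
$1$-Lipschitz $F:A\to H$ and every $\delta\in(0,1/2)$, we can write
$A=Z\cup X_1\cup\dots\cup X_N$ so that
\[
h^Q(F(Z))<\delta,\qquad N\le\exp\big(C\delta^{-\kappa}\log^8(1/\delta)\big),
\]
and $d(F(x),F(y))\ge C^{-1}\delta\,d(x,y)$ whenever $x,y$ lie in the same
$X_i$.
\end{teo}

We first prove a statement at one scale. It uses the normalization of
Section 2.4, but does not assume $\eps\le\eps_0$.

\begin{prop}\label{sep}
There is a set $\Sigma$ with $B^4\cap O\subset\Sigma\subset B^4$ and
$|\Sigma|\lesssim\eps^2/\eps_0^2$, such that $d(F(x),F(y))\gtrsim\delta$
whenever $x,y\in B^4\setminus\Sigma$ and $d(x,y)\ge r_4/100$.
\end{prop}

\begin{proof}
If $\eps>\eps_0$, take $\Sigma=B^4$. Otherwise
$\mu\gtrsim\mu\sigma\gtrsim\delta$ and $t\le2\mu$. Let
$b=c\sqrt{\mu\sigma}$ with $c$ small, and let
$\tau_+=\sup\{|v_j|:v\in B(0,2r_4)\}$. Call
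$(x,\tau)\in B^4\times[\tau_+,4\tau_+]$ good if $\beta\le b$ at $x$ and
$x\cdot\tau e$, and
\[
d(F(x),F(x\cdot\tau e))^j\le C(b+\mu),\qquad
\chi(V(x,\tau))\le\vartheta t .
\]
By Lemmas \ref{taylor}, \ref{lyons} and \ref{line}, the other pairs have
measure $\lesssim\eps^2\cL/\delta\le\eps^2/\eps_0^2$. Let $\Sigma$ be the
set of $x$ whose bad values of $\tau$ have measure at least $\tau_+/2$.

Let $x,y$ be as in the statement, and suppose $d(F(x),F(y))\le c^2\mu$. The
implicit constants below are independent of $c$ and $\vartheta$. Write
$x^{-1}y=\tau e+v$ with $v\perp e$. By \eqref{T},
$|\tau|\mu+\sigma|v|\lesssim b$. So $|v|\lesssim b/\sigma\le c$, whence
$|\tau|\gtrsim1$ and $\mu\lesssim b$.

Since $|\tau|\le\tau_+$, there are good pairs $(x,\tau_1)$ and $(y,\tau_2)$
with $\tau_1-\tau_2=\tau$. Put $x'=x\cdot\tau_1e$, $y'=y\cdot\tau_2e$ and
$\omega=F(x')^{-1}F(y')$. Then $\Pi(x'^{-1}y')=\Pi v$; in particular
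$x'^{-1}y'\perp e$. Also $d(F(x'),F(y'))\lesssim b^{1/j}$. Lemma
\ref{trans} with $\rho^j=b/\sigma$ gives
\[
|P\omega_j|\lesssim b^2/\sigma=c^2\mu .
\]
On the other hand,
$\omega=\xi(x,\tau_1e)^{-1}F(x)^{-1}F(y)\,\xi(y,\tau_2e)$, and the layers
below $j$ of both $\xi$'s are $O(b)$. Hence
\[
P\omega_j=\tau_2PV(y,\tau_2)-\tau_1PV(x,\tau_1)+O(c^2\mu+b^2)
=-\tau\varphi e+O((\vartheta+c^2)\mu).
\]
Since $|\tau\varphi e|\gtrsim\mu$, this is a contradiction for small
$\vartheta$ and $c$.
\end{proof}

We return to the original coordinates. For each $r=4^{-k}\le160/r_4$, take a
maximal $r_4r/10$-separated subset of $A$. Move each of its points by at
most $r_4r/100$, to a point $x_0$ where $\cE_k$ is at most its average over
the allowed positions. Call the balls $B=B(x_0,r_4r)$ \textbf{test balls}.
Each carries a set $\Sigma_B$ from Proposition \ref{sep}.

Let $c$ be small, and take a maximal $c\delta r$-separated subset of
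$A\cap\frac12B$. The balls of radius $c\delta r$ about its points that lie
inside $\Sigma_B$ are the \textbf{marks} of $B$. Call $B$ \textbf{active} if
it has a mark. A point of $A\cap\frac12B$ that lies in no mark of $B$ is
within $2c\delta r$ of $B\setminus\Sigma_B$. So for two such points,
\begin{equation}\label{unmarked}
d(x,y)\ge r_4r/40\quad\Longrightarrow\quad d(F(x),F(y))\gtrsim\delta r .
\end{equation}

\begin{prop}\label{count}
Outside a set of measure at most $2\delta$, each point lies in at most
$n_1=C\delta^{-\kappa}\cL^7$ marks and at most $n_2=\delta^{-Q}n_1$ active
balls.
\end{prop}

\begin{proof}
The marks of $B$ have total measure
$\lesssim(\cE_k(x_0)+\delta^{Q+4})\eps_0^{-2}r^Q$. A single mark has measure
$\approx\delta^Qr^Q$, so the term $\delta^{Q+4}$ can be dropped.

Let $B'$ be any ball, of radius $r'$. By Lemma \ref{carl}, the marks inside
$B'$ that come from scales $r\le r'$ have total measure
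$\lesssim\cL^2\eps_0^{-2}|B'|$. Only $O(\cL)$ larger scales contribute, each
by $O(|B'|)$. So the marks $S$ satisfy $\sum_{S\subset B'}|S|\le a|B'|$ with
$a\approx\delta^{-\kappa}\cL^6$. Active balls satisfy the same bound with
$a\approx\delta^{-Q-\kappa}\cL^6$.

For either family, order the balls containing a point by radius. A ball that
meets $S$ and is no larger lies in $3S$. This gives the John--Nirenberg
bound $\int(\sum1_S)^m\le m!\,(Ca)^m$ for all $m\ge1$. Hence
$\sum1_S\le Ca\cL$ outside a set of measure $\delta$.
\end{proof}

\begin{proof}[Proof of theorem]
We use a random version of the coding argument in \cite{J}. Partition each
test ball into the same bounded number of cells of diameter less than
$r_4r/40$. Independently for each active ball, switch it on with probability
$1/n_2$ and choose one of its cells uniformly. Let $X$ be the set of
$x\in A$ such that

\medskip
(I) every test ball with a mark containing $x$ is on, and

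(II) $x$ lies in the chosen cell of every ball that contains $x$ and is on.

\medskip\noindent
Let $x,y\in X$ be distinct. There is a test ball $B$ with
$x,y\in\frac12B$ and $r_4r/40\le d(x,y)<r_4r/10$. By (II), $B$ is not on. By
(I), neither point lies in a mark of $B$. So \eqref{unmarked} gives
$d(F(x),F(y))\gtrsim\delta\,d(x,y)$.

A point of $A$ satisfying the bounds of Proposition \ref{count} belongs to
$X$ with probability at least
\[
p_0=(Cn_2)^{-n_1}(1-1/n_2)^{n_2}\ge\exp(-C\delta^{-\kappa}\cL^8).
\]
Take $N=\lceil\cL/p_0\rceil$ independent copies of $X$. For some outcome,
the uncovered part of $A$ has measure $\lesssim\delta$, so its image has
content $\lesssim\delta$. Let $Z$ be its union with $Z_0$, and intersect all
the sets with the original domain. Finally, run the argument with a power of
$1/4$ comparable to a small multiple of the given $\delta$.
\end{proof}

\subsection{Consequences}

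\begin{co}
In the setting of Theorem \ref{main}, suppose $A$ is measurable and
$h^Q(F(A))\ge2\delta$. Then $F$ is $C/\delta$-biLipschitz on a subset of $A$
of measure at least $\exp(-C\delta^{-\kappa}\log^8(1/\delta))$.
\end{co}

\begin{proof}
Replace each $X_i$ by its closure in $A$. The images of these sets have
total content at least $\delta$, so one of the sets has measure
$\gtrsim\delta/N$.
\end{proof}

\section{Counterexamples}

We now show that the exponent cannot be lowered for any nonabelian Carnot
group $G$, even for maps defined on all of $G$.

\begin{teo}\label{lower}
Let $G$ be a Carnot group of step $s\ge2$. There are a Carnot group $H$ of
step $s$ and $c>0$ such that, for all $\delta\in(0,c)$ and $L\ge1$, some
$1$-Lipschitz map $F:G\to H$ has the following property. If
$B(0,1)=Z\cup X_1\cup\dots\cup X_N$, where $h^Q(F(Z))\le\delta$ and
$d(F(x),F(y))\ge d(x,y)/L$ on each $X_i$, then
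\[
N\ge c\exp\big(c\,\delta^{-(2-2/s)}/\log(2L)\big).
\]
\end{teo}

The construction sums oscillations over many scales, as in Assouad's
embedding \cite{As}. The gain from square summation is familiar from the
snowflake embeddings of Tao \cite{Ta} and Ryoo \cite{Ry}. The use of
vertical shortcuts at sparse scales to destroy biLipschitz pieces comes from
\cite{LLR}. The target is built from jet groups; compare \cite{NW}. Only the
general notation of Section 2.2 is kept, and constants depend only on $G$.

\subsection{Jet Groups}

Fix a unit vector $e\in\g_s$. Let $x\mapsto\bar x$ be the projection onto
$\bar G=G/\mathbb Re$. Let $D^ku$ denote the array of $k$-fold
left-invariant horizontal derivatives of $u$.

For $a\in\{s-1,s\}$, let $\mathcal P_a$ be the space of polynomials
$G\to\mathbb C^m$ of homogeneous degree less than $a$, with $m$ a large
constant. They are invariant under $\mathbb Re$, so $\bar G$ acts on them by
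left translation. Put $J_a=\mathcal P_a\rtimes\bar G$, with the homogeneous
polynomials of degree $k$ in layer $a-k$. A nonzero right-invariant
horizontal field is a coordinate derivative in suitable graded coordinates,
so it maps degree $k$ onto degree $k-1$. Hence $J_a$ is a Carnot group.

For smooth $u$, let $T_xu\in\mathcal P_a$ be its Taylor polynomial at $x$,
and put $j_au(x)=(T_xu,\bar x)$. By homogeneity,
$d(j_au(x),j_au(y))\lesssim\lambda$ if and only if
\begin{equation}\label{jet}
d(\bar x,\bar y)\lesssim\lambda\quad\text{and}\quad
|T_xu-T_yu|\lesssim\lambda^a\ \text{ on }B(x,\lambda).
\end{equation}
The stratified Taylor inequality \cite[Corollary 1.44]{FS} says that
$|u-T_xu|\lesssim\|D^au\|_\infty\lambda^a$ on $B(x,\lambda)$. So $j_au$ is
$C$-Lipschitz if $\|D^au\|_\infty\lesssim1$. Taking $a=s$ also gives
\begin{equation}\label{vert}
|u(x\cdot\tau e)-u(x)|\lesssim\|D^su\|_\infty|\tau| .
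\end{equation}
Our target is $H=J_{s-1}\times J_s\times G$.

\subsection{A Map with Many Pieces}

\begin{proof}[Proof of Theorem \ref{lower}]
It suffices to construct a $C$-Lipschitz map and then dilate it.

\medskip\noindent\textbf{Step 1: the map.}
There is a smooth $\psi:G\to\mathbb C^{m_0}$, with all left-invariant
derivatives bounded, such that
\[
1\le|\psi|\le C,\qquad\psi(x\cdot\tau e)=\exp(2\pi i\tau)\,\psi(x).
\]
To build it, multiply $\exp(2\pi i\langle x,e\rangle)$ by a bump function of
$\bar x$ equal to $1$ on the unit ball. Translate on the left by lifts of a
$1$-net of $\bar G$, sort the translates into $m_0$ classes with disjoint
supports, and sum each class.

Define $\beta\le1$ by $\beta^{s/(s-1)}=C_*\delta$, with $C_*$ large. Let
$\ell\approx\log(2L)$ be an integer for which $\omega=2^{-\ell}$ satisfies
$\omega^{1/s}\le c/L$, with $c$ small. Put
\[
M=\lfloor c\beta^{-2}/\ell\rfloor,\qquad T=M\ell,\qquad
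r_k=2^{-k},\qquad\rho_n=\omega^n .
\]
Let $c_0=d(0,e)/10$ and $C_0=10\,d(0,e)$. Choose a maximal
$C_0\rho_n$-separated set $Y_n\subset G$. Let $\chi_n$ equal $1$ on the balls
$B(z,c_0\rho_n)$, $z\in Y_n$, be supported in their doubles, and satisfy
$|D^a\chi_n|\lesssim\rho_n^{-a}$. For $1\le n\le M$ and
$(n-1)\ell\le k<n\ell$, put
\[
\psi_k=r_k^{s-1}\,\psi\circ\Delta_{1/r_k},\qquad
u_k=\big(1+(\exp(2\pi i\rho_n^s/r_k^s)-1)\chi_n\big)\psi_k .
\]
Then, for $0\le a\le s$,
\begin{equation}\label{uk}
|D^au_k|\lesssim r_k^{s-1-a},\qquad|u_k-\psi_k|\lesssim\rho_n^s/r_k .
\end{equation}
If $\chi_n(x)=1$, then $\chi_n(x\cdot\rho_n^se)=0$, and therefore
\begin{equation}\label{equal}
u_k(x\cdot\rho_n^se)=u_k(x).
\end{equation}

Let $p$ be a large constant and $m=pm_0$. Place $u_k$ in the block of
$\mathbb C^m=(\mathbb C^{m_0})^p$ numbered $k\bmod p$. For signs
$\epsilon_k$ put $U_k=\beta\sum_{l\le k}\epsilon_lu_l$. We have
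$\beta^2T\le c$. So Kolmogorov's maximal inequality for random signs, and
Fubini's theorem, give signs for which
\[
A=\{x\in B(0,1):|D^{s-1}U_k(x)|\le1\text{ for all }k<T\}
\]
has at least half the measure of $B(0,1)$.

Let $\theta_k$ equal $1$ within distance $C_1r_k$ of $A$, vanish beyond
distance $2C_1r_k$, and satisfy $|D^a\theta_k|\lesssim r_k^{-a}$, where
$C_1=3+C_0$. Define
\[
U=\beta\sum_{k<T}\epsilon_k\theta_ku_k,\qquad
W=r_T^s\,\psi\circ\Delta_{1/r_T},\qquad
F=(j_{s-1}U,\ j_sW,\ \Delta_\omega).
\]
Near a point $y$, the terms with $C_1r_k>\dist(y,A)$ add up to zero or to
some $U_k$. Since $|D^sU_k|\lesssim1/r_k$, we get
$|D^{s-1}U_k(y)|\lesssim1$. At most two other terms are nonzero near $y$.
Thus $|D^{s-1}U|\lesssim1$. Also $|D^sW|\lesssim1$, so $F$ is $C$-Lipschitz.

\medskip\noindent\textbf{Step 2: the garbage set misses half of $A$.}
Let $x,y\in A$, $r=d(x,y)$, and $d(F(x),F(y))\le\lambda$. Put
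$\lambda'=\beta^{-1/(s-1)}\lambda$. The third component of $F$ gives
$r\lesssim\lambda/\omega$. We claim that either $r\lesssim\lambda'$, or
$r\approx\rho_n$ for some integer $n$.

We may assume that $r/\lambda$ is large. By \eqref{jet} there is
$x'=x\cdot\tau e$ within $O(\lambda)$ of $y$. Then $|\tau|\approx r^s$ and
$d(F(x),F(x'))\lesssim\lambda$, so
\[
|U(x)-U(x')|\lesssim\lambda^{s-1},\qquad|W(x)-W(x')|\lesssim\lambda^s .
\]
Choose $k$ with $2^{-s-1}r_k^s<|\tau|\le r_k^s/2$. If $k\ge T$, then
$|W(x)-W(x')|\gtrsim|\tau|$, so $r\lesssim\lambda$. If $k$ is within $p$ of
$\ell\mathbb Z$, then $r\approx\rho_n$ for some $n$; this includes all
possible negative $k$.

In the remaining case, look at block $k\bmod p$. We have $\theta_k=1$ at $x$
and $x'$, and $|\psi_k(x)-\psi_k(x')|\gtrsim r_k^{s-1}$. The correction
$u_k-\psi_k$ and the finer terms of the block are $O(2^{-p}r_k^{s-1})$ by
\eqref{uk}. The coarser terms change by $O(2^{-p}r_k^{s-1})$ between $x$ and
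$x'$, by \eqref{vert}. For large $p$ we get
$\beta r^{s-1}\lesssim\lambda^{s-1}$, which proves the claim.

Only boundedly many $\rho_n$ satisfy
$\lambda\lesssim\rho_n\lesssim\lambda/\omega$. Let $S\subset H$ have
diameter at most $\lambda$. Applying the doubling property once at each of
these scales, we cover $A\cap F^{-1}(S)$ by boundedly many balls of radius
$\lambda'$. Its projection to $\bar G$ has diameter $\lesssim\lambda$. By
Fubini's theorem,
\[
|A\cap F^{-1}(S)|\lesssim\lambda^{Q-s}\lambda'^{\,s}
=\lambda^Q/(C_*\delta).
\]
So for large $C_*$, the set $A\cap Z$ has outer measure at most $|A|/2$.

\medskip\noindent\textbf{Step 3: every piece is small.}
Let $X=X_i\cap A$. Fix $1\le n<M$, put $\rho=\rho_n$ and
$\lambda=\omega^{1/s}\rho$, and write $v'=v\cdot\rho^se$. We claim that if
$z\in Y_n$ and $v_0\in B(z,c_0\rho/4)$, then $v_0$ and $v_0'$ are not both
within distance $\lambda$ of $X$.

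Otherwise there are $x,y\in X$ with $x\in B(z,c_0\rho/2)$ and
$d(x',y)\le2\lambda$. For $v\in B(x,\lambda)$ we estimate $U(v)-U(v')$. The
terms with $r_k\le\lambda$ total $O(\lambda^{s-1})$. For the others,
$\theta_k=1$ at $v$ and $v'$, and $k<(n+1)\ell$. There are three cases.

\medskip
(I) If $k\ge n\ell$, then $\psi_k(v)=\psi_k(v')$. By \eqref{uk}, these terms
contribute $\lesssim\rho_{n+1}^s/\lambda\le\lambda^{s-1}$.

(II) If $(n-1)\ell\le k<n\ell$, the contribution is zero by \eqref{equal}.

(III) By \eqref{vert}, the terms with $k<(n-1)\ell$ contribute
$\lesssim\rho^s/\rho_{n-1}\le\lambda^{s-1}$.

\medskip\noindent
Taylor's inequality now gives $|T_xU-T_{x'}U|\lesssim\lambda^{s-1}$ on
$B(x,\lambda)$. Also $W$ is invariant under $v\mapsto v'$. By \eqref{jet},
\[
d(F(x),F(y))\lesssim\lambda\lesssim\omega^{1/s}d(x,y),
\]
contrary to the choice of $\omega$. This proves the claim.

Let $V_n$ be the $3C_0\rho_n$-neighborhood of $X$. There are
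$\gtrsim|V_n|/\rho^Q$ points $z\in Y_n$ within $C_0\rho$ of $X$. The
corresponding balls $B(z,c_0\rho/4)$ and $B(z',c_0\rho/4)$ are disjoint and
lie in $V_n$. Since $3C_0\rho_{n+1}\le\lambda$, the claim shows that half of
their total measure lies outside $V_{n+1}$. Thus
$|V_{n+1}|\le(1-c')|V_n|$, and $X$ has outer measure $\lesssim(1-c')^M$.

With Step 2 this gives $N\gtrsim(1-c')^{-M}$. The theorem follows, because
$M\ge c\beta^{-2}/\ell-1$ and $\beta^{-2}\approx\delta^{-(2-2/s)}$.
\end{proof}

\end{document}
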